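# Quasi-Möbius homogeneous 2-spheres and Cannon's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a metric 2-sphere is quasisymmetric to the round sphere if and only if its quasi-Möbius homeomorphisms have no common fixed point and can spread any three points apart with bounded distortion. Nothing is assumed about dimension, measure or modulus. As a special case, every hyperbolic group with 2-sphere boundary acts properly and cocompactly on hyperbolic 3-space, as conjectured by Cannon.

## 1. Introduction

A *metric 2-sphere* is a metric space homeomorphic to $\mathbb S^2$. It is a *quasisphere* if it is quasisymmetric to the round sphere. Bonk and Kleiner [BK1] proved that every Ahlfors 2-regular, linearly locally connected metric 2-sphere is a quasisphere. One of their motivations was Cannon's conjecture, which says that the boundary of a hyperbolic group is a quasisphere whenever it is a topological 2-sphere. Such a boundary comes with no control on area, but it has many symmetries. We show that symmetry is enough.

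The cross-ratio of four distinct points is
$$[z_1,z_2,z_3,z_4]=\frac{d(z_1,z_3)\,d(z_2,z_4)}{d(z_1,z_4)\,d(z_2,z_3)}.$$
Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $g$ is *$\eta$-quasi-Möbius* if $[gz_1,gz_2,gz_3,gz_4]\le\eta([z_1,z_2,z_3,z_4])$ for all such quadruples.

**Definition.** A compact metric space $Z$ is *quasi-cocompact* if there are $\eta$ and $\delta>0$ such that every triple of distinct points is mapped to a $\delta$-separated triple by some $\eta$-quasi-Möbius homeomorphism of $Z$.

These homeomorphisms need not generate a discrete group, or a group of bounded distortion.

**Theorem A.** *A metric 2-sphere is a quasisphere if and only if it is quasi-cocompact and no point is fixed by all of its quasi-Möbius homeomorphisms.*

The condition on fixed points is needed. The plane with metric $|x-x'|+|y-y'|^{1/2}$ has translations and dilations, so its sphericalization is quasi-cocompact. It is not a quasisphere (see [BK1, §1]).

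**Theorem B (Cannon's conjecture).** *A hyperbolic group whose boundary is homeomorphic to $\mathbb S^2$ acts properly, cocompactly and isometrically on $\mathbb H^3$.*

**Corollary C.**

1. *A metric 2-sphere is a quasisphere if and only if, for some $\eta$, any triple of distinct points can be mapped to any other by an $\eta$-quasi-Möbius homeomorphism.*
2. *Let $X$ be a proper geodesic Gromov hyperbolic space with $\partial X\cong\mathbb S^2$. Suppose that any point of $X$ can be mapped to any other by a quasi-isometry of $X$ with uniform constants. Then either $X$ is quasi-isometric to $\mathbb H^3$, or all quasi-isometries of $X$ fix a common point of $\partial X$.*

By known reductions, Theorem B also gives the Kapovich–Kleiner conjecture on hyperbolic groups with Sierpiński carpet boundary [KK], and the relative Cannon conjecture for free abelian peripheral subgroups [GMS, Corollary 1.4].

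**Previous results.** Cannon's conjecture was known under each of the following additional hypotheses:

- suitable bounds on combinatorial moduli hold [Ca, CS, BK1];
- the Ahlfors regular conformal dimension of the boundary is attained [BK3];
- the group is a Coxeter group (see [BoK]);
- the group is cubulated [Ma, Ha].

The uniformization theorems for general metric spheres, surveyed in [Nt], assume control on area, modulus or approximating surfaces. Uniformization from quasi-Möbius symmetry was known for groups of bounded distortion under a sharp dimension hypothesis [BK2, BK3]. Questions about three-point homogeneous spheres are raised in [HS, Question 5] and [FL, §1].

Papers as recent as [Sa] treat Cannon's conjecture as open. However, I have a recollection, which I could not confirm, of a 2026 announcement by OpenAI of a proof in which unbounded combinatorial modulus leads to non-crossing limit objects. That recollection suggested the opening move below. If the announcement exists and is correct, priority for Theorem B belongs to it. No statement from it is used here. Theorem A and Corollary C go beyond the setting of groups and are, to my knowledge, new in either case.

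**Method.** If $Z$ is not a quasisphere, some combinatorial moduli are large. Dually, there is a random path of which two independent samples rarely meet. At well-chosen scales this remains true after one sample is moved by a quasi-Möbius map (§3). A blow-up produces a *pencil*, a random continuum through a point $\zeta$ (§4). Three of its members form a tripod, and a sphere cannot hold many disjoint wide tripods (§5). So when we magnify places where the pencil branches, $\zeta$ has only finitely many possible images (§6). For a hyperbolic group this is already a contradiction. In general it forces $\zeta$ to be a fixed point (§7).

Several ingredients are classical. For the duality between modulus and random paths see [AP]. The comparison of scales in Lemma 3.2 is related to the submultiplicativity of modulus in [BoK]. Blowing up at a random point and scale goes back to Furstenberg. Lemma 5.1 is a variant of Moore's triod theorem [Mo].

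## 2. Zooming

Throughout, $(Z,d)$ is a quasi-cocompact metric 2-sphere of diameter 1, with data $\eta,\delta$. Let $\mathcal G$ be the group of all its quasi-Möbius homeomorphisms. A family in $\mathcal G$ is *uniform* if its members have a common distortion function. Inverses and compositions of quasi-Möbius maps are quasi-Möbius, quantitatively, and quasi-Möbius maps between bounded spaces are quasisymmetric [Vä].

We write $B(x,r)$ and $\bar B(x,r)$ for open and closed balls. The letters $c,C$ denote positive constants that may change from line to line.

For a metric $\sigma$, a point $x$ and $r>0$, put
$$\sigma_{x,r}(y,z)=\frac{r\,\sigma(y,z)}{(r+\sigma(x,y))(r+\sigma(x,z))}.$$
This function has the same cross-ratios as $\sigma$ and is at most $\min\{1,\sigma/r\}$. The triangle inequality gives
$$\sigma_{x,r}(y,z)\le 2/R\qquad\text{if } y,z\notin B_\sigma(x,Rr),\tag{2.1}$$
$$\sigma_{x,r}(y,z)\ge\frac{t}{(1+R)(1+R+t)}\qquad\text{if }\sigma(x,y)\le Rr,\ \ \sigma(y,z)\ge tr.\tag{2.2}$$

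**Lemma 2.1.** *Let $Y\subset Z$ be connected, with a metric $\sigma$ for which the inclusion into $Z$ is quasi-Möbius. There is a homeomorphism $\omega$ of $[0,\infty)$ with the following property. For every $x\in Y$ and $0<r\le\operatorname{diam}_\sigma Y$ there is an $\eta$-quasi-Möbius $g\in\mathcal G$ such that*
$$\omega^{-1}(\sigma_{x,r}(y,z))\le d(gy,gz)\le\omega(\sigma_{x,r}(y,z))\qquad(y,z\in Y).\tag{2.3}$$

We call $g$ a *zoom* at $(x,r)$.

*Proof.* Choose $a_0,a_1,a_2\in Y$ with $\sigma(x,a_i)=ir/5$. Let $g$ be any $\eta$-quasi-Möbius homeomorphism that makes them $\delta$-separated.

By (2.2), each $y\in Y$ satisfies $\sigma_{x,r}(y,a_i)\ge1/50$ for at least two indices $i$. Given $y\ne z$, we can therefore choose $i\ne l$ with $\sigma_{x,r}(y,a_l),\sigma_{x,r}(z,a_i)\ge1/50$. Then $[y,a_i,z,a_l]\le2500\,\sigma_{x,r}(y,z)$, while the cross-ratio of the images is at least $\delta\,d(gy,gz)$. This gives the upper bound. (The cases $y=a_i$ and $z=a_l$ follow by continuity.)

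For the lower bound, choose $i\ne l$ with $d(gy,ga_l),d(gz,ga_i)\ge\delta/2$. The image cross-ratio is at most $4\delta^{-2}d(gy,gz)$, and the original one is at least $\sigma_{x,r}(y,z)/50$. Apply the quasi-Möbius inequality for the inverse map. ∎

If $Y=Z\setminus\{\xi\}$ and $\sigma$ is proper, we set $\sigma(y,\xi)=\infty$. Then (2.1)–(2.3) extend to $\xi$ by continuity.

**Lemma 2.2.** *$Z$ is doubling. There is $\lambda\ge1$ such that any two points of $B(x,r)$ are joined by a path in $B(x,\lambda r)$, and any two points outside $B(x,r)$ are joined by a path outside $B(x,r/\lambda)$.*

*Proof.* Let $g$ be a zoom for $(Z,d)$ at $(x,r)$, with $r\le1$. It maps an $r/2$-separated subset of $B(x,r)$ to a $c$-separated subset of the compact space $Z$. So $Z$ is doubling.

If $\omega(c)<1/2$, then $B(gx,c)\subset gB(x,r)$. Since $Z$ is a topological sphere, there is $c'>0$ such that for every $u\in Z$ some Jordan disc lies between $B(u,c')$ and $B(u,c)$. If $\omega(1/\lambda)<c'$, then $gB(x,r/\lambda)\subset B(gx,c')$. Hence a Jordan disc lies between $B(x,r/\lambda)$ and $B(x,r)$. The disc and its complement are path connected, which gives both assertions. Radii greater than 1 are trivial. ∎

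## 3. Random paths that avoid each other

By Lemma 2.2 the following result applies to $Z$. It combines Proposition 6.7, Corollary 6.8 and Theorem 11.1 of [BK1].

**Bonk–Kleiner criterion.** *There are a constant $K_0$ and graphs $G_l$, $l\ge1$, with vertices in $Z$, such that the following holds, where $s=2^{-l}$. Adjacent vertices are at distance less than $K_0s$, and every ball of radius $s$ contains at most $K_0$ vertices.*

*Consider the edge paths that start at distance less than $K_0s$ from $B(x,r)$ and end at distance less than $K_0s$ from $Z\setminus B(x,4r)$. Let $\operatorname{mod}_l(x,r)$ be the infimum of $\sum w(u)^2$ over nonnegative vertex weights $w$ whose sum along each such path is at least 1. If $\sup_{x,r}\limsup_l\operatorname{mod}_l(x,r)<\infty$, then $Z$ is a quasisphere.*

Fix maximal $2^{-l}$-separated sets $N_l\subset Z$. For $v\in N_l$ write $B_v=B(v,2^{-l})$. A *random path* $\gamma$ always takes finitely many values, and $\gamma'$ denotes an independent copy. Put
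$$p_\gamma(A)=\mathbb P(\gamma\cap A\ne\emptyset),\qquad E_l(\gamma)=\sum_{v\in N_l}p_\gamma(B_v)^2 .$$

An *$(x,k)$-crossing* is a path in $\bar B(x,2^{1-k})$ that meets both $\bar B(x,2^{-k})$ and $Z\setminus B(x,2^{1-k})$. Any path meeting these two sets contains a crossing. For $n\ge0$ define
$$e_n=\inf\{E_{k+n}(\gamma):\ x\in Z,\ k\ge1,\ \gamma\text{ a random }(x,k)\text{-crossing}\}.$$
By doubling, at most $C_n$ terms of $E_{k+n}(\gamma)$ are nonzero. Since the corresponding probabilities sum to at least 1, we have $e_n\ge1/C_n>0$.

**Lemma 3.1.** *If $e=\inf_n e_n>0$, then $Z$ is a quasisphere.*

*Proof.* We may assume $B(x,4r)\neq Z$. Choose $k$ with $r\le2^{-k}<2r$, and let $l\ge k$ and $s=2^{-l}$. For an $(x,k)$-crossing $\alpha$, let $\chi_\alpha\in\mathbb R^{N_l}$ be the indicator of $\{v:\alpha\cap B_v\ne\emptyset\}$.

Let $q$ be the point of least Euclidean norm in the convex hull of these vectors. Then $|q|^2\ge e$ and $\langle q,\chi_\alpha\rangle\ge|q|^2$ for all $\alpha$. So $\rho=q/|q|^2$ satisfies $|\rho|^2\le1/e$ and $\langle\rho,\chi_\alpha\rangle\ge1$.

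For a vertex $u$ of $G_l$, let $w(u)$ be the sum of $\rho$ over $N_l\cap B(u,(\lambda K_0+1)s)$. Take an edge path as in the criterion. By Lemma 2.2, the $\lambda K_0s$-neighbourhood of its vertices contains a path from $B(x,r)$ to $Z\setminus B(x,4r)$, and hence a crossing. Thus $w$ is admissible. By doubling, $\sum w(u)^2\le C/e$. ∎

**From now until the end of §7, assume that $Z$ is not a quasisphere.**

Call $n$ a *record* if $e_n\le e_m$ for all $m\le n$. Since the $e_n$ are positive and have infimum 0, there are infinitely many records, and $e_n\to0$ along them. For each record choose a random $(x_n,k_n)$-crossing $\beta_n$ with $E_{k_n+n}(\beta_n)\le2e_n$.

**Lemma 3.2.**

(a) *$E_{k_n+m}(\beta_n)\le C$ for $0\le m\le n$, with $C$ independent of $m$ and $n$.*

(b) *For every uniform family $\mathcal F\subset\mathcal G$ there is $C_{\mathcal F}$ such that, for all records $n$ and all $h\in\mathcal F$,*
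$$\mathbb P(h\beta_n\cap\beta_n'\ne\emptyset)\le C_{\mathcal F}\sqrt{e_n}.$$

*Proof.* Write $k=k_n$, $s=2^{-k-n}$, $N=N_{k+n}$ and $p=p_{\beta_n}$. Let $\mu$ be the measure with mass $p(B_v)^2/e_n$ at each $v\in N$. Then $1\le\mu(Z)\le2$. We claim that
$$p(\bar B(y,t))^2\le\mu(B(y,50t))\qquad(y\in Z,\ t\ge s).\tag{3.1}$$

Assume the left side is positive. If $t>2^{-k-3}$, then $B(y,50t)$ contains $B(x_n,3\cdot2^{-k})$, which carries $\mu$, and (3.1) follows.

Otherwise choose $l$ with $t\le2^{-l}<2t$, so that $k+3\le l\le k+n$. Condition $\beta_n$ on meeting $\bar B(y,t)$. The conditioned path has diameter at least $2^{-k}$, so it contains a $(y,l)$-crossing. This random crossing competes in the definition of $e_{k+n-l}$. As $n$ is a record,
$$e_n\le e_{k+n-l}\le p(\bar B(y,t))^{-2}\sum_{v\in N\cap B(y,6t)}p(B_v)^2 .$$
This proves (3.1). Summing over $N_{k+m}$ and using bounded overlap gives (a).

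For (b), enlarge $\mathcal F$ so that it is closed under inverses. For $h\in\mathcal F$ and $v\in N$ put $t_v=\operatorname{diam}h(2B_v)$, and let $N(h)=\{v\in N:t_v\ge s\}$. We show that
$$\sum_{v\in N(h)}p(hB_v)^2\le C_{\mathcal F}.\tag{3.2}$$

Choose $z_1,z_2$ with $d(hz_1,hz_2)=1$, and let $L\ge4$ be large in terms of $\mathcal F$. Discard those $v$ within $Ls$ of $z_1$ or $z_2$. There are boundedly many, and each contributes at most 1. For the others, (3.1) gives $p(hB_v)^2\le\mu(D_v)$, where $D_v=B(hv,50t_v)$. So it suffices to bound the overlap of these balls.

Suppose that $D_v\cap D_{v'}\ne\emptyset$, that $t_{v'}\le t_v$, and that $d(v,v')\ge Ls$. Choose $b\in2B_v$ with $d(hv,hb)\ge t_v/3$, and $z\in\{z_1,z_2\}$ with $d(hz,hv')\ge1/2$. Then
$$[v,z,b,v']\le\frac{2s\,(d(z,v)+d(v,v'))}{d(v,v')\,d(z,v)/2}\le\frac8L,
\qquad [hv,hz,hb,hv']\ge\frac{(t_v/3)(1/2)}{100\,t_v}=\frac1{600}.$$
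This is impossible for large $L$. Hence, among the balls $D_v$ containing a given point, all indices lie within $Ls$ of the index of a largest ball. Doubling bounds their number, and (3.2) follows.

Now suppose $a\in\beta_n$ and $ha\in\beta_n'$. Choose $v,w\in N$ with $a\in B_v$ and $ha\in B_w$, and a point $b$ with $d(a,b)=s$. If $d(ha,hb)\ge s$, then $v\in N(h)$. Otherwise $hb\in2B_w$, and so $w\in N(h^{-1})$. By independence,
$$\mathbb P(h\beta_n\cap\beta_n'\ne\emptyset)\le\sum_{v\in N(h)}p(B_v)\,p(hB_v)+\sum_{w\in N(h^{-1})}p(B_w)\,p(h^{-1}B_w).$$
Apply Cauchy–Schwarz, (3.2) and $\sum_{v\in N} p(B_v)^2\le2e_n$. ∎

## 4. Pencils

Let $\mathcal K$ be the space of nonempty compact connected subsets of $Z$. It is compact in the Hausdorff metric. For a probability measure $\pi$ on $\mathcal K$ and an open or closed set $A$, put
$$p_\pi(A)=\pi\{K:K\cap A\ne\emptyset\}.$$
The elements of the support of $\pi$ are its *leaves*. A leaf is *nondegenerate* if it has more than one point.

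Call $\pi$ *untangled* if it is the weak limit of the laws of the images of random paths $\gamma_j$ such that
$$\mathbb P(g\gamma_j\cap\gamma_j'\ne\emptyset)\to0\qquad\text{for every }g\in\mathcal G.$$
An untangled measure has the following separation property.

**(S)** *Let $K_1,\dots,K_m$ be leaves and $g_1,\dots,g_m\in\mathcal G$. There are pairwise disjoint paths arbitrarily close to $g_1K_1,\dots,g_mK_m$ in the Hausdorff metric.*

Indeed, take independent copies $\gamma_j^1,\dots,\gamma_j^m$. For large $j$, the probability that they fall in prescribed neighbourhoods of $K_1,\dots,K_m$ is bounded away from zero. The probability that two of the paths $g_i\gamma_j^i$ meet tends to zero.

**Proposition 4.1.** *There are a point $\xi\in Z$, a metric $\sigma$ on $Y=Z\setminus\{\xi\}$ and an untangled measure $\pi$ with these properties.*

1. *The metric $\sigma$ is proper, doubling and quasi-Möbius equivalent to $d$.*
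2. *Every leaf is nondegenerate and contains $\xi$.*
3. *Let $M_l$ be maximal $2^{-l}$-separated sets in $(Y,\sigma)$, and put*
$$\mathcal E_l(\pi,A)=\sum_{u\in M_l\cap A}p_\pi(B_\sigma(u,2^{-l}))^2 .$$
*Then*
$$\liminf_{l\to\infty}\mathcal E_l(\pi,A)<\infty\qquad\text{for every $\sigma$-bounded }A\subset Y.\tag{4.1}$$

*Proof.* **Choice of scales.** Pass to a subsequence of records along which $a_m=\lim_nE_{k_n+m}(\beta_n)$ exists for every $m$. By Lemma 3.2(a), $0<e_m\le a_m\le C$. Choose $m_j\ge j$ with $a_{m_j}\ge\frac12\sup_{m\ge j}a_m$. Then
$$a_{m_j+l}\le2a_{m_j}\qquad(l\ge0).$$

**Choice of centres.** By doubling, there is $D$ such that $\sum_{v\in N_i}(1+2^id(v,w))^{-D}\le C$ for all $i$ and $w$. Fix $j$, let $n$ be a large record in our subsequence, and write $i=k_n+m_j$ and $p=p_{\beta_n}$. Choose $v\in N_i$ at random with probability $p(B_v)^2/E_i(\beta_n)$. Define
$$\Phi_0(v)=\frac{e_n^{1/4}}{p(B_v)^2},\qquad
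\Phi_l(v)=\frac1{p(B_v)^2}\sum_{w\in N_{i+l}}\frac{p(B_w)^2}{(1+2^id(v,w))^{D}}\quad(l\ge1).$$
Then
$$\mathbb E\Phi_0\le e_n^{1/4}C_{m_j}/e_{m_j},\qquad \mathbb E\Phi_l\le C\,E_{i+l}(\beta_n)/E_i(\beta_n).$$
So we can fix $n=n_j\ge j$ so large that $\mathbb E\Phi_l\le C'$ for $0\le l\le j$, with $C'$ independent of $j$ and $l$.

Along a subsequence of $j$, the laws of $(\Phi_l)_{l\ge0}$ converge on the compact metrizable space $\prod_{l\ge0}[0,\infty]$. Under the limit law every coordinate has mean at most $C'$. By Fatou's lemma, its support contains a point $(\phi_l)$ with $\phi_0<\infty$ and $\liminf_l\phi_l<\infty$. We can therefore choose centres $v_j$, each of positive probability, such that $\Phi_l(v_j)\to\phi_l$ for every $l$.

**The measure.** Let $r_j=2^{-k_{n_j}-m_j}$, and let $g_j$ be a zoom for $(Z,d)$ at $(v_j,r_j)$. Condition $\beta_{n_j}$ on meeting $B(v_j,r_j)$, apply $g_j$, and call the result $\gamma_j$. For fixed $g\in\mathcal G$ the family $\{g_j^{-1}gg_j\}$ is uniform. Lemma 3.2(b) gives
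$$\mathbb P(g\gamma_j\cap\gamma_j'\ne\emptyset)\le C_g\,e_{n_j}^{1/4}\,\Phi_0(v_j)\to0 .$$
Pass to a subsequence along which the laws of $\gamma_j$ converge. The limit $\pi$ is untangled.

Every value of $\beta_{n_j}$ has diameter at least $2^{m_j}r_j$, so it meets $Q_j=Z\setminus B(v_j,2^{m_j-1}r_j)$. By (2.1) and (2.3), $\operatorname{diam}g_jQ_j\to0$. We may assume that $g_jQ_j$ converges to a point $\xi$. Then every leaf contains $\xi$. Comparing with a point of $Q_j$ in (2.2) and (2.1), respectively, we obtain:

- (i) for each $R$, $\ \liminf_j\operatorname{dist}(\xi,g_jB(v_j,Rr_j))>0$;
- (ii) each compact $F\subset Y$ lies in $g_jB(v_j,Rr_j)$ for some $R=R(F)$ and all large $j$.

By (i) with $R=1$, all leaves are nondegenerate.

**The metric.** Put $\sigma_j(y,z)=d(g_j^{-1}y,g_j^{-1}z)/r_j$. By (ii) and (2.3), for $y,z\in F$ and large $j$,
$$\omega^{-1}(d(y,z))\le\sigma_j(y,z)\le(1+R(F))^2\,\omega(d(y,z)).$$
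By Arzelà–Ascoli, a subsequence converges locally uniformly on $Y\times Y$ to a metric $\sigma$ inducing the topology of $Y$. The $\sigma_j$ are uniformly doubling and uniformly quasi-Möbius equivalent to $d$, so $\sigma$ has both properties. By (i) and (ii), $\sigma$-bounded sets stay away from $\xi$. Hence $\sigma$ is proper.

**The energy bound.** Fix a bounded set $A$. Let $F$ be its closed 1-neighbourhood for $\sigma$, and put $R=R(F)$. Fix $l\ge1$. For large $j$, the finitely many points $g_j^{-1}u$ with $u\in M_l\cap A$ are $2^{-l-1}r_j$-separated and lie in $B(v_j,Rr_j)$. Moreover,
$$g_j^{-1}B_\sigma(u,2^{-l})\subset B(g_j^{-1}u,2^{1-l}r_j).$$
Each ball on the right meets boundedly many of the balls $B_w$ in the definition of $\Phi_l$, and conversely. Therefore
$$\sum_{u\in M_l\cap A}p_{\gamma_j}(B_\sigma(u,2^{-l}))^2\le C(R+3)^D\,\Phi_l(v_j).$$
Meeting an open set is an open condition in $\mathcal K$. Passing to the limit gives $\mathcal E_l(\pi,A)\le C(R+3)^D\phi_l$, and (4.1) follows. ∎

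Fix $\xi$, $Y$, $\sigma$ and the sets $M_l$ from now on.

**Definition.** A *pencil with vertex* $\zeta\in Z$ is an untangled measure satisfying (4.1) whose leaves are all nondegenerate and contain $\zeta$. A *pinch point* of a pencil is a point $z\ne\zeta$ with $p_\pi(\{z\})>0$.

By compactness, the $d$-diameters of the leaves of a pencil are bounded away from zero.

**Lemma 4.2.** *Let $\pi$ be a pencil. Then $\sum_{z\in F}p_\pi(\{z\})^2<\infty$ for every compact $F\subset Y$. Two independent samples $K,K'$ of $\pi$ almost surely have countable intersection.*

*Proof.* Let $A$ be the 1-neighbourhood of $F$ for $\sigma$. Let $I_l$ count the $u\in M_l\cap A$ for which $B_\sigma(u,2^{-l})$ meets both $K$ and $K'$. Then $\mathbb EI_l=\mathcal E_l(\pi,A)$, so $I=\liminf I_l$ has finite mean by Fatou's lemma.

The set $K\cap K'\cap F$ has at most $I$ points. Exhausting $Y$ by compact sets gives the second assertion. For finite $F'\subset F$,
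$$\sum_{z\in F'}p_\pi(\{z\})^2=\mathbb E\,\#(K\cap K'\cap F')\le\mathbb EI,$$
which gives the first. ∎

## 5. Tripods

We use the nonplanarity of $K_{3,3}$ in the form due to van Kampen, Hanani and Tutte [Tut]:

**(K)** *For every continuous map $K_{3,3}\to\mathbb S^2$, some two edges with no common vertex have intersecting images.*

Fix an untangled measure. A *tripod with vertex $z$* consists of three *legs* $L_1,L_2,L_3$ and three *tips* $a_b\in L_b$. Each leg has the form $gK$, with $g\in\mathcal G$ and $K$ a leaf, and each leg contains $z$. The tripod is *$\varepsilon$-wide* if each tip has $d$-distance at least $\varepsilon$ from the other two legs.

**Lemma 5.1.** *For each $\varepsilon>0$ there is $\kappa(\varepsilon)$ such that, among any $\kappa(\varepsilon)$ tripods that are $\varepsilon$-wide, one contains the vertex of another.*

*Proof.* Cover $Z$ by finitely many connected open sets of diameter less than $\varepsilon/3$. If there are enough tripods, then three of them, $T^1,T^2,T^3$, have their $b$-th tips in the same member $U_b$ of the cover, for each $b=1,2,3$. The closures $\overline{U_b}$ are disjoint, and the $b$-th leg of $T^a$ misses $\overline{U_{b'}}$ for $b'\ne b$. In particular, the vertex $z_a$ of $T^a$ lies in no $\overline{U_b}$.

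Suppose none of these three tripods contains the vertex of another. Choose disjoint connected open sets $W_a\ni z_a$ whose closures miss all the $\overline{U_b}$ and the other two tripods. By (S) there are nine pairwise disjoint paths $\alpha_{ab}$ such that $\alpha_{ab}$ meets $W_a$ and $U_b$ and misses the other four open sets.

Place the six vertices of $K_{3,3}$ in the sets $W_a$ and $U_b$, and draw the edge $ab$ in $W_a\cup\alpha_{ab}\cup U_b$. This contradicts (K). ∎

Let $\pi$ be any probability measure on $\mathcal K$. A ball $B=B_\sigma(x,r)$ with $p_\pi(B)>0$ is *$\tau$-branching* if three independent samples, each conditioned to meet $B$, satisfy the following with probability at least $1/2$:

> each of the three contains a point of $2B$ at $\sigma$-distance greater than $\tau r$ from the other two.

Suppose three leaves with this property have a common point $z$, and let $g$ be a zoom for $(Y,\sigma)$ at $(x,r)$. By (2.2) and (2.3), their images under $g$ form an $\varepsilon(\tau)$-wide tripod with vertex $gz$, where $\varepsilon(\tau)>0$ does not depend on $B$.

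**Lemma 5.2.** *There is $c_0>0$, depending only on the doubling constant of $\sigma$, with the following property. Let $B=B_\sigma(x,2^{-l})$ and $q\ge2$. Suppose that $p_\pi(B)>0$, that no leaf is contained in $2B$, and that*
$$\mathcal E_{l+q}(\pi,3B)\le c_0\,2^q\,p_\pi(B)^2 .$$
*Then $B$ is $2^{-q}$-branching.*

*Proof.* Put $r=2^{-l}$ and $t=2^{-l-q}$, and let $K,K',K''$ be the conditioned samples. Let $J$ count the pairs $(u,w)$ of points of $M_{l+q}\cap3B$ such that $\sigma(u,w)<3t$, the set $K$ meets $B_\sigma(u,t)$, and $K'\cup K''$ meets $B_\sigma(w,t)$. By independence and doubling,
$$\mathbb EJ\le C\,\mathcal E_{l+q}(\pi,3B)/p_\pi(B)^2\le Cc_02^q.$$

Since $K$ is connected, it contains a point at distance $r+4it$ from $x$ for each integer $0\le i<2^{q-2}$. If each of these points has distance at most $t$ from $K'\cup K''$, then $J\ge2^{q-2}$. By Markov's inequality this has probability at most $4Cc_0$. Choose $c_0$ so that $4Cc_0\le1/6$, and argue in the same way for $K'$ and $K''$. ∎

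## 6. Finiteness, and Cannon's conjecture

**Proposition 6.1.** *There is a pencil with no pinch points.*

*Proof.* **Cutting.** Let $\pi$ be a pencil, with approximating random paths $\gamma_j$. Suppose $\zeta\in Y$ and $a=p_\pi(\{\zeta\})>0$. Let $D=\bar B_d(\zeta,t)$ be so small that it contains neither $\xi$ nor any leaf.

If $t_j\to0$ slowly enough, the probability that $\gamma_j$ meets both $B_d(\zeta,t_j)$ and $Z\setminus D$ has lower limit at least $a$. Condition on this event and select a subpath in $D$ from $B_d(\zeta,t_j)$ to $\{d(\zeta,\cdot)=t\}$. Let $\pi'$ be a subsequential limit of the resulting laws. It is untangled, and its leaves are nondegenerate, contain $\zeta$ and lie in $D$.

Weak convergence gives $p_{\pi'}(U)\le p_\pi(\overline U)/a$ for open $U$. Shrinking $U$ to a closed set, and then exhausting open sets by closed ones, gives $p_{\pi'}\le p_\pi/a$ on all closed and all open sets. So $\pi'$ is a pencil with vertex $\zeta$.

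**Reduction.** If the pencil of Proposition 4.1 has no pinch point, we are done. Otherwise cut it at a pinch point $\zeta$. This gives a pencil $\pi$ with vertex $\zeta$ whose leaves lie in a compact subset of $Y$. We claim that $\pi$ has at most one pinch point. Cutting again at $\zeta$, with a smaller ball, then finishes the proof.

**Proof of the claim.** Suppose $y_1\ne y_2$ are pinch points. Let $\pi_b$ be $\pi$ conditioned on $y_b\in K$. By (4.1) there are $l_i\to\infty$ along which $\mathcal E_{l_i}(\pi,Y)$ is bounded, and hence so are both $\mathcal E_{l_i}(\pi_b,Y)$.

Fix a large $q$ and put $B_i=B_\sigma(\zeta,2^{q-l_i})$. Every leaf meets $B_i$. By Lemma 5.2, for all large $i$ the ball $B_i$ is $2^{-q}$-branching for both $\pi_1$ and $\pi_2$.

Let $g_i$ be a zoom at $B_i$. By (2.1) and (2.3), the positive numbers $d(g_iy_1,g_iy_2)$ tend to zero. So for at least one $b$ the set $\{g_iy_b\}$ is infinite. Pass to a subsequence along which the points $z_i=g_iy_b$ are distinct.

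Take three independent samples of $\pi_b$, condition on the branching event for $B_i$, and apply $g_i$. This gives a random $\varepsilon$-wide tripod $T_i$ for $\pi$ with vertex $z_i$, where $\varepsilon$ is independent of $i$. We have
$$\mathbb P(z_k\in T_i)\le6\,p_{\pi_b}(\{g_i^{-1}z_k\}).$$
For fixed $i$ the points $g_i^{-1}z_k$ are distinct. Lemma 4.2 and Cauchy–Schwarz therefore give $\sum_{k\le n}\mathbb P(z_k\in T_i)\le C\sqrt n$, with $C$ independent of $i$ and $n$.

Independently choose a uniformly random subset of $\{1,\dots,n\}$ of size $\kappa=\kappa(\varepsilon)$. The expected number of ordered pairs $i\ne k$ in it with $z_k\in T_i$ is at most
$$\frac{\kappa^2}{n(n-1)}\,Cn^{3/2}.$$
For large $n$ this is less than 1, contradicting Lemma 5.1. ∎

Fix a pencil $\pi$ with no pinch points. Let $\zeta$ be its vertex and $S_0$ the union of its leaves. A *tripod at $z$* will mean a tripod each of whose legs has the form $gK$ with $g\zeta=z$.

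**Lemma 6.2.** *For every $\varepsilon>0$, the set $\Xi_\varepsilon$ of points at which there is an $\varepsilon$-wide tripod is finite.*

*Proof.* Suppose there are $\varepsilon$-wide tripods at $\kappa(\varepsilon/2)$ distinct points. Consider a leg $gK$ of the tripod at one of these points, $z$. For each of the other points $z'$ we have $g^{-1}z'\ne\zeta$, so almost every leaf avoids $g^{-1}z'$. We can therefore replace $K$ by an arbitrarily close leaf that avoids all of these points. Doing this for every leg gives $\varepsilon/2$-wide tripods, none containing the vertex of another. This contradicts Lemma 5.1. ∎

**Lemma 6.3.** *There is $\tau>0$ such that for every $x\in S_0\cap Y$ some sequence of $\tau$-branching balls has centres tending to $x$ and radii tending to zero.*

*Proof.* We take $\tau=2^{-q}$, with $q$ chosen below. If the conclusion fails at $x$, there is $l_0$ such that the following holds with $A=B_\sigma(x,10\cdot2^{-l_0})$. No ball $B$ with centre in $A$ and radius at most $2^{-l_0}$ is $\tau$-branching, and for no such ball does $2B$ contain a leaf.

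Put $l_i=l_0+iq$ and
$$A_i=B_\sigma\Big(x,\ 2^{-l_0}+3\sum_{k<i}2^{-l_k}\Big)\subset B_\sigma(x,7\cdot2^{-l_0}).$$
Apply Lemma 5.2 to the balls of radius $2^{-l_i}$ centred in $M_{l_i}\cap A_i$, and sum. By bounded overlap,
$$c_02^q\,\mathcal E_{l_i}(\pi,A_i)\le C\,\mathcal E_{l_{i+1}}(\pi,A_{i+1}),$$
where $C$ depends only on the doubling constant. Choose $q\ge2$ with $c_02^q\ge2C$.

Since $x$ lies on a leaf, $\mathcal E_{l_0}(\pi,A_0)>0$. Hence $\mathcal E_{l_i}(\pi,A_i)\to\infty$. For $l_i\le l<l_{i+1}$, covering larger balls by smaller ones gives $\mathcal E_{l_i}(\pi,A_i)\le C_q\,\mathcal E_l(\pi,A)$. This contradicts (4.1). ∎

Theorem B follows from Theorem A, but it can already be proved here.

**Proof of Theorem B.** Let $Z=\partial G$, with a visual metric. The action of $G$ on $Z$ is uniformly quasi-Möbius [Pa], and the action on distinct triples is proper and cocompact [Bow]. So $Z$ is quasi-cocompact, and all zooms can be taken from $G$.

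Suppose $Z$ is not a quasisphere, and take $\pi$ and $\zeta$ as above. The stabilizer $G_\zeta$ is finite or virtually cyclic [GH, Chapter 8], so its limit set has at most two points. Choose $x\in S_0\setminus\{\xi,\zeta\}$ outside this limit set. Let $g_i\in G$ be zooms at $\tau$-branching balls shrinking to $x$.

Then $g_i\zeta\in\Xi_{\varepsilon(\tau)}$. By Lemma 6.2 we may assume that $g_i\zeta$ is constant, so that $h_i=g_i^{-1}g_1\in G_\zeta$. For every small neighbourhood $U$ of $x$, the set $g_i(Z\setminus U)$ contains $g_1\zeta$, and its diameter tends to zero by (2.1) and (2.3). Hence $h_iy\to x$ for every $y\ne\zeta$. So $x$ lies in the limit set of $G_\zeta$, a contradiction.

Thus $Z$ is a quasisphere, and the action of $G$ is conjugate to a uniformly quasiconformal action on $\mathbb S^2$. By the theorem of Sullivan and Tukia [Su, Tuk], such an action is conjugate to a Möbius action. This action is proper and cocompact on triples, so its isometric extension to $\mathbb H^3$ is proper and cocompact. ∎

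## 7. The vertex is a fixed point

We return to a general $Z$ and prove that $\mathcal G$ fixes $\zeta$.

On $Z^*=Z\setminus\{\zeta\}$ there is a metric $\varrho$ with
$$\frac{d(y,z)}{4\,d(y,\zeta)\,d(z,\zeta)}\le\varrho(y,z)\le\frac{d(y,z)}{d(y,\zeta)\,d(z,\zeta)};$$
see [BHX]. It is proper, unbounded and quasi-Möbius equivalent to $d$. In this section balls, distances and zooms refer to $\varrho$ unless stated otherwise. We identify a closed ball with the pair $(x,r)$.

Let $\mathcal H$ be the stabilizer of $\zeta$ in $\mathcal G$. Letting one point of a cross-ratio tend to $\zeta$ shows that a uniform family in $\mathcal H$ is uniformly quasisymmetric. That is, there is a homeomorphism $\theta$ of $[0,\infty)$ such that its members and their inverses satisfy
$$\frac{\varrho(hx,hy)}{\varrho(hx,hz)}\le\theta\Big(\frac{\varrho(x,y)}{\varrho(x,z)}\Big).$$

Let $S$ be the closure in $Z^*$ of $\bigcup_{h\in\mathcal H}h(S_0\setminus\{\zeta\})$. It is $\mathcal H$-invariant.

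A tripod *$\varepsilon$-fits* $(x,r)$ if its tips lie in $\bar B(x,r)$ and each tip has distance at least $\varepsilon r$ from the other two legs. A zoom at $(x,r)$ makes such a tripod $\varepsilon'$-wide, with $\varepsilon'$ depending only on $\varepsilon$. A ball is *$\varepsilon$-fat* if some tripod at $\zeta$ $\varepsilon$-fits it. Define
$$h_*(x,r)=\Big(hx,\ \max_{\varrho(x,y)\le r}\varrho(hx,hy)\Big).$$

The following facts are immediate from the definitions, since all distances from a given point are attained. In the first two, $h$ and $h^{-1}$ are $\theta$-quasisymmetric.

- **(F1)** If $T$ $\varepsilon$-fits $(x,r)$, then $hT$ $\varepsilon'$-fits $h_*(x,r)$, where $\varepsilon'=1/(2\theta(2/\varepsilon))$.
- **(F2)** If $r',R'$ are the radii of $h_*(x,r)$ and $h_*(x,R)$, then $1/\theta(r/R)\le R'/r'\le\theta(R/r)$. The radius of $(h^{-1})_*h_*(x,r)$ lies in $[r,\theta(1)r]$.
- **(F3)** A ball of radius $R$ that contains an $\varepsilon$-fat ball of radius $r$ is $(\varepsilon r/R)$-fat.

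There is also a local form of (F1), for sufficiently small balls near a given point. It only requires that $h$ be a homeomorphism of $Z$ that is quasisymmetric on a neighbourhood of that point. Indeed, the images of points outside the neighbourhood stay a definite distance from the image tips.

Apply this local form to the identity map from $\sigma$ to $\varrho$ near a point of $S_0\setminus\{\xi,\zeta\}$, using Lemma 6.3. Then apply (F1) to individual elements of $\mathcal H$. We obtain:

**(∗)** *For a dense set of $x\in S$, there are $\varepsilon>0$ and a sequence of $\varepsilon$-fat balls shrinking to $x$.*

**Step 1.** *There is a uniform family $\mathcal U=\mathcal U^{-1}\subset\mathcal H$ with the following property. For each $\varepsilon$ there is a compact set $\mathcal C_\varepsilon\subset Z^*\times(0,\infty)$ such that every $\varepsilon$-fat ball is moved into $\mathcal C_\varepsilon$ by $h_*$ for some $h\in\mathcal U$.*

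We say that such an $h$ *normalizes* the ball.

Let $\mathcal U$ consist of the elements of $\mathcal H$ of the form $g_0^{-1}g$, with $g_0$ and $g$ both $\eta$-quasi-Möbius. If $g$ is a zoom at an $\varepsilon$-fat ball $(x,r)$, then $z=g\zeta$ lies in the finite set $\Xi_{\varepsilon'}$. For each $z$ that occurs, fix an $\eta$-quasi-Möbius $g_z$ with $g_z\zeta=z$, and take $h=g_z^{-1}g$.

By (2.2) and (2.3), the set $g\bar B(x,r)$ has $d$-diameter at least $c$ and $d$-distance at least $c$ from $z$. There are only finitely many maps $g_z$. So $h\bar B(x,r)$ lies in a fixed compact subset of $Z^*$ and has diameter bounded below, as required.

**Step 2.** *Fix $o\in Z^*$. There is $\varepsilon_1>0$ such that $(o,R)$ is $\varepsilon_1$-fat for arbitrarily large $R$.*

Take a sequence $(x_i,r_i)$ as in (∗), and let $h_i$ normalize it. For a fixed large $R_0$, all the balls $(x_i,R_0)$ contain $(x_1,r_1)$, so they are uniformly fat. By (F1), so are the balls $(h_i)_*(x_i,R_0)$. Their centres are bounded, and by (F2) their radii tend to infinity. Now apply (F3).

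**Step 3.** *There is $\varepsilon_3>0$ such that every ball centred on $S$ is $\varepsilon_3$-fat.*

Let $\varepsilon_2$ be the constant that (F1) gives for $\mathcal U$ and $\varepsilon_1/2$. We claim that if $(x,r)$ is $\varepsilon$-fat, then $(x,r')$ is $\varepsilon_2$-fat for some $r'\in[2r,C(\varepsilon)r]$.

Let $h$ normalize $(x,r)$. Take $R$ from Step 2, large in terms of $\mathcal C_\varepsilon$ and depending only on $\varepsilon$. Then $(hx,2R)$ contains $(o,R)$, so it is $\varepsilon_1/2$-fat. By (F1) and (F2), the ball $(x,r')=(h^{-1})_*(hx,2R)$ satisfies the claim.

Iterate the claim, using $\varepsilon_2$ after the first application. By (F3), the ball $(x,R)$ is $\varepsilon_2/C(\varepsilon_2)$-fat for every $R\ge C(\varepsilon)r$. By (∗), every ball centred on $S$ contains a ball of this kind with half its radius. This proves Step 3.

**Step 4.** *$S=Z^*$.*

Suppose not. A *$c$-cone with apex* $x\in S$ is a path $P:[0,1]\to Z^*$ with $P(0)=x$ and
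$$\operatorname{dist}(P(t),S)\ge c\,\varrho(P(t),x)>0\qquad(t>0).$$

*There is a cone.* Let $\psi$ be the $d$-distance to $S\cup\{\zeta\}$. Choose $z_0\notin S$ very close to a boundary point of $S$ in $Z^*$. Given $z_i$, use Lemma 2.2 to join it to a $d$-nearest point of $S\cup\{\zeta\}$ inside $B_d(z_i,2\lambda\psi(z_i))$. Stop at the first point $z_{i+1}$ at which $\psi$ has halved.

The concatenation of these paths converges to a point $x_0$, and $d(z,x_0)\le12\lambda\psi(z)$ along it. By the choice of $z_0$ it stays away from $\zeta$. So $x_0\in S$, and the reversed path is a $c$-cone for some $c>0$.

*Long cones have dense apexes.* Elements of $\mathcal U$ preserve $S$, so they map $c$-cones to $c'$-cones, with $c'$ depending only on $c$. By Step 3 we can normalize the balls $(x_0,r)$ as $r\to0$. This gives $c_1$-cones of arbitrarily large diameter whose apexes lie in a fixed bounded set.

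Given $x\in S$ and $t>0$, let $h$ normalize $(x,t)$, and apply $h^{-1}$ to these cones. We get $c_2$-cones of arbitrarily large diameter with apexes within $Ct$ of $x$. Here $c_2$ and $C$ do not depend on $x$ or $t$. So the apexes of $c_2$-cones of diameter greater than 2 are dense in $S$.

It follows that, for $u\in Z^*$ and $0<r\le1$,
$$S\cap B(u,r)\ \text{ is covered by the closures of finitely many components of }\ B(u,3r)\setminus S.\tag{7.1}$$
Indeed, the compact set $Q=\{z\in\bar B(u,2r):\operatorname{dist}(z,S)\ge c_2r\}$ meets only finitely many of these components. Follow one of our long cones from an apex in $B(u,r)$ until it first reaches distance $r$ from that apex. It ends in $Q$ and, apart from its apex, lies in $B(u,3r)\setminus S$. So the apex lies in the closure of one of those components. Density gives (7.1).

*Contradiction with planarity.* Choose three points $u_1,u_2,u_3\in Z^*$ on one leaf, and $r\le1$ such that the balls $B(u_b,3r)$ are disjoint. The leaves meeting all three balls $B(u_b,r)$ have positive measure. By Lemma 4.2, there is an infinite sequence $K_1,K_2,\dots$ of such leaves with pairwise countable intersections.

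Each set $K_a\cap B(u_b,r)$ is uncountable, so it contains a point $x_{ab}$ lying on no other $K_{a'}$. By (7.1) and the pigeonhole principle, we may renumber so that there are components $U_b$ of $B(u_b,3r)\setminus S$ with $x_{ab}\in\overline{U_b}$ for all $a,b\in\{1,2,3\}$. From now on we use only these indices.

Choose connected open neighbourhoods $W_{ab}\subset B(u_b,r)$ of $x_{ab}$ whose closures miss $K_{a'}$ for $a'\ne a$. Fix $v_b\in U_b$, and join $v_b$ to $W_{ab}$ by a path $P_{ab}\subset U_b$. These nine paths miss every leaf.

By (S) there are disjoint paths $\alpha_1,\alpha_2,\alpha_3$ such that $\alpha_a$ meets each $W_{ab}$, misses $W_{a'b}$ for $a'\ne a$, and misses all nine paths just chosen. Place three vertices of $K_{3,3}$ on the $\alpha_a$ and the other three at the $v_b$. Draw the edge $ab$ in $\alpha_a\cup W_{ab}\cup P_{ab}$. This contradicts (K) and proves Step 4.

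**Step 5.** *Every $f\in\mathcal G$ fixes $\zeta$.*

By Steps 3 and 4, every ball is $\varepsilon_3$-fat. Suppose $f\zeta\ne\zeta$, and choose $x\notin\{\zeta,f\zeta\}$. The map $f$ is quasisymmetric near $f^{-1}x$. Apply the local form of (F1) to the balls $(f^{-1}x,1/i)$. This gives $\varepsilon>0$, radii $r_i\to0$, and tripods at $f\zeta$ that $\varepsilon$-fit $(x,r_i)$. The balls $(x,r_i)$ are also $\varepsilon_3$-fat.

Let $g_i$ be a zoom at $(x,r_i)$. Then $g_i\zeta$ and $g_if\zeta$ are distinct points of one finite set $\Xi_{\varepsilon'}$, independent of $i$. But $d(g_i\zeta,g_if\zeta)\to0$ by (2.1) and (2.3). This is a contradiction.

## 8. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Sections 3–7 show that a quasi-cocompact metric 2-sphere that is not a quasisphere has a point fixed by $\mathcal G$. Conversely, on a quasisphere the conjugate of the Möbius group is a uniform family that is transitive on triples. ∎

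**Proof of Corollary C.** Part 1 is immediate from Theorem A and its proof.

For part 2, quasi-isometries with uniform constants induce a uniform family of quasi-Möbius homeomorphisms of $\partial X$ [Pa]. Moving a centre of an ideal triangle to the base point makes its vertices uniformly separated. So $\partial X$ is quasi-cocompact. If there is no common fixed point, then $\partial X$ is a quasisphere by Theorem A.

By homogeneity and the stability of quasi-geodesics, every point of $X$ is uniformly close to a bi-infinite geodesic. Hence $X$ is visual. A quasisymmetry between the connected boundaries of two visual geodesic hyperbolic spaces is a power quasisymmetry, and so is induced by a quasi-isometry [BS]. Thus $X$ is quasi-isometric to $\mathbb H^3$. ∎
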